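# The Wasserstein resolvent is a contraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a proper lower semicontinuous functional on the 2-Wasserstein space of a separable Hilbert space, $\lambda$-convex along generalized geodesics. We prove that its resolvent (the JKO step) with step $\tau$ is $(1+\lambda\tau)^{-1}$-Lipschitz whenever $1+\lambda\tau>0$. The constant is optimal. This settles a problem going back to Ambrosio, Gigli and Savaré. The proof extends to geodesic spaces of nonnegative curvature. We also show that the abstract convexity hypothesis of Ambrosio, Gigli and Savaré does not imply contraction.

## 1. The problem and the results

Let $\mathbb H$ be a separable Hilbert space, and let $\mathcal P_2=\mathcal P_2(\mathbb H)$ be the space of probability measures with finite second moment $m_2$. Write $W^2(\mu,\nu)=\min\mathbb E|X-Y|^2$, the minimum being over $X\sim\mu$, $Y\sim\nu$. For $F:\mathcal P_2\to(-\infty,\infty]$ with domain $D(F)=\{F<\infty\}$, the *resolvent* is
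$$J_\tau\mu=\operatorname*{argmin}_\nu\ \Phi_\tau(\mu,\nu),\qquad \Phi_\tau(\mu,\nu)=F(\nu)+\frac{W^2(\mu,\nu)}{2\tau}.$$

Geodesics are always minimizing and of constant speed. A nonempty set $B$ is *weakly convex* if any two of its points are joined by some geodesic lying in $B$.

**Definition.** $F$ is *$\lambda$-convex along generalized geodesics with bases in $B$* if the following holds. For all $\mu\in B$ and $\nu_0,\nu_1\in D(F)$ there are random variables $X\sim\mu$ and $Y_i\sim\nu_i$, with both pairs $(X,Y_i)$ optimal, such that $\nu_t=\operatorname{law}((1-t)Y_0+tY_1)$ satisfies
$$F(\nu_t)\le(1-t)F(\nu_0)+tF(\nu_1)-\frac\lambda2t(1-t)\,\mathbb E|Y_1-Y_0|^2,\qquad 0\le t\le1.\tag{1}$$

The definition in [AGS, §9.2] is the case $B=D(F)$. This set is then weakly convex, as one sees by taking $\mu=\nu_0$. The definition used in [DFN] is the case $B=\mathcal P_2$.

Condition (1) is the standard hypothesis in the theory of Wasserstein gradient flows, and it makes the flow $e^{-\lambda t}$-Lipschitz. Whether the resolvent obeys the corresponding bound was asked in [AGS, Remark 4.0.5(c)], and again in [CC] and [Cr]. See the account in [DFN].

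### Previously known results

- Resolvents of convex functions are nonexpansive in CAT(0) spaces, by work of Jost [Jo] and Mayer [Ma]. This covers $\mathcal P_2(\mathbb R)$ but no higher dimension.
- For general $F$ satisfying (1), [AGS, Lemma 4.2.4] and Carlen–Craig [CC, Theorem 1.3] give contraction up to additive terms involving $F$ or its slope. The best known modulus of continuity was local $\frac12$-Hölder continuity, due to Di Marino, Farinelli and Naldi [DFN].
- Nonexpansiveness was known under stronger hypotheses: convexity along all couplings [CSS], or along "2-base" generalized geodesics [DFN]. Both fail for the entropy in dimension at least two.
- Han and Zhu [HZ] recently proved it for internal energies on $\mathbb R^n$ satisfying McCann's condition, and for several related energies and constraints. These include the projection onto $\{\rho\le1\}$, which answered a question of [DMSV]. Their method linearizes the Euler–Lagrange and Monge–Ampère equations and applies a Bochner identity, so it uses the differential structure of the energy. They also show that geodesic convexity alone does not suffice.

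### New results

Define the *gap* $G_\tau(\mu,\nu)=\Phi_\tau(\mu,\nu)-\inf\Phi_\tau(\mu,\cdot)$.

**Theorem A.** *Let $B\subset\mathcal P_2(\mathbb H)$ be weakly convex. Let $F$ be proper, $W$-lower semicontinuous, and $\lambda$-convex along generalized geodesics with bases in $B$. Let $\tau>0$ and $\alpha:=1+\lambda\tau>0$. Then $J_\tau\mu$ exists and is unique for every $\mu\in\overline B$, and for all $\mu,\mu'\in\overline B$,*
$$\alpha\,W^2(J_\tau\mu,J_\tau\mu')\ \le\ 2\tau\,G_\tau(\mu',J_\tau\mu)\ \le\ \alpha^{-1}W^2(\mu,\mu').\tag{2}$$
*In particular,*
$$W(J_\tau\mu,J_\tau\mu')\le\frac{W(\mu,\mu')}{1+\lambda\tau}.$$

The constant is optimal: for $F=\frac\lambda2m_2$ the resolvent is the dilation by $1/\alpha$. No regularity or particular form of $F$ is assumed.

Next let $(\mathcal M,d)$ be a geodesic space and put $c=d^2/2$. The space has *nonnegative curvature* if, for every geodesic $(x_s)$ of speed $L$ and every point $y$,
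$$s\mapsto d^2(x_s,y)-L^2s^2\quad\text{is concave.}\tag{3}$$
For a geodesic $\gamma$ starting at $x$, let $\partial_\gamma c(y)$ be the right derivative of $s\mapsto c(\gamma_s,y)$ at $0$. Call $z$ a *$t$-interpolant of $y_0,y_1$ with base $x$* if
$$\partial_\gamma c(z)\ge(1-t)\,\partial_\gamma c(y_0)+t\,\partial_\gamma c(y_1)\quad\text{for every such }\gamma.\tag{4}$$
On a Riemannian manifold, away from the cut locus, this says $\exp_x^{-1}z=(1-t)\exp_x^{-1}y_0+t\exp_x^{-1}y_1$. It is the first-order form of the inequality defining the variational $c$-segments of Léger, Todeschi and Vialard [LTV], so those segments satisfy it.

**Theorem B.** *Let $\mathcal M$ be a complete geodesic space of nonnegative curvature, and let $B\subset\mathcal M$ be weakly convex. Let $f$ be proper and lower semicontinuous, with $f\ge-C(1+d(o,\cdot))$ for some $C$ and $o$. Suppose that for all $x\in B$, $y_0,y_1\in D(f)$ and $t\in(0,1)$, some $t$-interpolant $z$ with base $x$ satisfies $f(z)\le(1-t)f(y_0)+tf(y_1)$. Then every resolvent of $f$ is well defined and $1$-Lipschitz on $\overline B$.*

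Chapter 4 of [AGS] is written under a weaker, purely metric hypothesis, Assumption 4.0.1. For $\lambda=0$ it asks that for all $w,v_0,v_1\in D(\phi)$ there be a curve $\gamma$ from $v_0$ to $v_1$ with
$$\begin{aligned}\phi(\gamma_t)&\le(1-t)\phi(v_0)+t\phi(v_1),\\ d^2(w,\gamma_t)&\le(1-t)d^2(w,v_0)+td^2(w,v_1)-t(1-t)d^2(v_0,v_1).\end{aligned}\tag{5}$$
In that generality the answer is negative.

**Theorem C.** *There is a smooth function $\phi$ on a closed convex cap of $\mathbb S^2$ which satisfies (5) along smooth curves, and whose resolvent is not $1$-Lipschitz for some $\tau>0$.*

### The idea

The argument shares some features with Carlen and Gangbo's treatment of the variance-constrained JKO step [CG, §§3 and 5]. They split the cost as
$$\tfrac12W^2(\mu,\nu)=\tfrac12m_2(\mu)+\tfrac12m_2(\nu)-T(\mu,\nu),\qquad T(\mu,\nu)=\max\mathbb E\langle X,Y\rangle.\tag{6}$$
They handle the second moments by multipliers and dilations, and they certify a minimizer by showing that the defect in Young's inequality vanishes.

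Our gap is such a defect. With $\Psi=\tau F+\frac12m_2$ and $\Psi^*(\mu)=\sup_\nu[T(\mu,\nu)-\Psi(\nu)]$,
$$\tau G_\tau(\mu,\nu)=\Psi(\nu)+\Psi^*(\mu)-T(\mu,\nu).$$
A dilation like theirs removes $\lambda$. The main step is to freeze the candidate $\nu$ and move the datum $\mu$. The gap then satisfies an eikonal inequality, so its square root is Lipschitz in $\mu$. We never differentiate the minimizer. Passing to a square root in this way is familiar from Otto–Villani [OV].

## 2. The gap principle

We use the following elementary fact twice.

**Lemma 1.** *Let $k$ be semiconcave on an interval, and let $l\le k$ with equality at an interior point $s$. If $l$ is differentiable at $s$, then so is $k$, and $k'(s)=l'(s)$.*

*Proof.* The contact gives $k'_-(s)\le l'(s)\le k'_+(s)$. Semiconcavity gives $k'_+(s)\le k'_-(s)$. ∎

Let $\mathcal M$ be a complete geodesic space satisfying (3). Call $z$ *admissible for $(x,y_0,y_1,t)$* if
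$$d^2(x,z)\le(1-t)d^2(x,y_0)+td^2(x,y_1)-t(1-t)\,q\tag{7}$$
holds for each of the following values of $q$:

- **(i)** $q=d^2(y_0,y_1)$.
- **(ii)** $q=(a_1-a_0)^2$, whenever $(x_s)_{|s|\le\delta}$ is a unit-speed geodesic with $x_0=x$ for which both two-sided derivatives $a_i=\frac d{ds}c(x_s,y_i)\big|_{s=0}$ exist.

**Proposition 2.** *Let $B\subset\mathcal M$ be weakly convex. Let $f$ be proper and lower semicontinuous, with $f\ge-C(1+d(o,\cdot))$. Suppose that for all $x\in B$, $y_0,y_1\in D(f)$ and $t\in(0,1)$, some admissible $z$ satisfies $f(z)\le(1-t)f(y_0)+tf(y_1)$. Put*
$$g(x)=\inf_y\,[f(y)+c(x,y)],\qquad G(x,y)=f(y)+c(x,y)-g(x).$$
*Then for each $x\in\overline B$ the infimum is attained at a unique point $Jx$. For each $y\in D(f)$, the function $\sqrt{2G(\cdot,y)}$ is $1$-Lipschitz on $\overline B$. Moreover,*
$$d^2(Jx,Jx')\le2G(x',Jx)\le d^2(x,x')\qquad(x,x'\in\overline B).\tag{8}$$

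*Proof.* **Step 1: existence and continuity.** Let $x$ range over a bounded set. The lower bound on $f$ shows that $g(x)$ is finite and that the infimum may be restricted to a fixed bounded set of points $y$. The corresponding functions $c(\cdot,y)$ are uniformly Lipschitz there. Hence $g$ is Lipschitz on bounded sets, and so is $G(\cdot,y)$ for each $y\in D(f)$.

Let $x\in B$ and let $z$ be as in the hypothesis. From $G(x,z)\ge0$ and (7),
$$\tfrac12t(1-t)\,q\le(1-t)G(x,y_0)+tG(x,y_1).\tag{9}$$
With $t=\frac12$ and $q$ as in (i), this gives
$$d^2(y_0,y_1)\le4G(x,y_0)+4G(x,y_1).\tag{10}$$
By continuity, (10) holds for all $x\in\overline B$. For such $x$, minimizing sequences are therefore Cauchy. Completeness and lower semicontinuity give a minimizer $Jx$, which is unique by (10). Also $d^2(Jx,Jx')\le4G(x',Jx)\to0$ as $x'\to x$, so $J$ is continuous on $\overline B$.

**Step 2: lower bounds for the gap.** Let $x\in B$ and $y\in D(f)$. In (9) take $y_0=Jx$ and $y_1=y$, divide by $t$, and let $t\downarrow0$. For every $q$ in (i) or (ii) we obtain
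$$q\le2G(x,y).\tag{11}$$
In particular,
$$d^2(Jx,y)\le2G(x,y),\tag{12}$$
and (12) extends to $x\in\overline B$ by continuity.

**Step 3: the eikonal inequality.** Fix $y\in D(f)$ and a unit-speed geodesic $(x_s)$ in $B$. Put $E(s)=G(x_s,y)$. The functions $s\mapsto c(x_s,y)$ and $s\mapsto g(x_s)$ are Lipschitz, so both are differentiable at almost every interior $s$. Fix such an $s$, and call their derivatives $a_1$ and $a_0$ respectively. Thus $E'(s)=a_1-a_0$.

Put $y_0=Jx_s$. By (3), the function $r\mapsto f(y_0)+c(x_r,y_0)$ is semiconcave. It lies above $r\mapsto g(x_r)$, with equality at $r=s$. By Lemma 1, $r\mapsto c(x_r,y_0)$ is differentiable at $s$ with derivative $a_0$. So (11) applies at the base $x_s$ with $q=(a_1-a_0)^2$, and
$$E'(s)^2\le2E(s)\qquad\text{for almost every }s.$$
For $\varepsilon>0$, the function $\sqrt{2E+\varepsilon}$ is Lipschitz and its derivative has modulus at most $1$ almost everywhere. Let $\varepsilon\downarrow0$. Since $B$ is weakly convex, $\sqrt{2G(\cdot,y)}$ is $1$-Lipschitz on $B$, and hence on $\overline B$.

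**Step 4: conclusion.** Take $y=Jx$. Since $G(x,Jx)=0$, Step 3 gives $2G(x',Jx)\le d^2(x,x')$. The other inequality in (8) is (12) at the point $x'$. ∎

## 3. Proof of Theorem A

We use the following standard facts [AGS, Proposition 7.1.5, Theorems 7.2.2 and 7.3.2]. The space $\mathcal P_2(\mathbb H)$ is complete and geodesic, and it satisfies (3). Each of its geodesics is the linear interpolation of an optimal coupling of the endpoints.

**Step 1: generalized geodesics are admissible.** Let $X,Y_0,Y_1,\nu_t$ be as in the Definition, and put $Q=\mathbb E|Y_1-Y_0|^2$. Then
$$\begin{aligned}W^2(\mu,\nu_t)&\le\mathbb E|X-(1-t)Y_0-tY_1|^2\\&=(1-t)W^2(\mu,\nu_0)+tW^2(\mu,\nu_1)-t(1-t)Q.\end{aligned}$$
It therefore suffices to show that $q\le Q$ in both cases. In case (i) this follows from the definition of $W$.

In case (ii), a unit-speed geodesic through $\mu$ has the form $\mu_s=\operatorname{law}(X+sV)$ with $X\sim\mu$ and $\mathbb E|V|^2=1$. By gluing along $X$, we may realize $X,V,Y_0,Y_1$ on one probability space. Then
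$$\tfrac12W^2(\mu_s,\nu_i)\le\tfrac12\mathbb E|X+sV-Y_i|^2,$$
with equality at $s=0$. Both sides are differentiable at $0$, so their derivatives agree: $a_i=\mathbb E\langle V,X-Y_i\rangle$. By Cauchy–Schwarz, $(a_1-a_0)^2\le Q$.

**Step 2: the case $\lambda=0$.** We check the lower bound required by Proposition 2. Fix $\mu\in B$ and $\nu_0\in D(F)$. By lower semicontinuity there is $\delta>0$ such that $F\ge F(\nu_0)-1$ on the ball of radius $\delta$ about $\nu_0$.

Given $\nu_1\in D(F)$, put $R=W(\mu,\nu_0)+W(\mu,\nu_1)$ and $t=\delta/(\delta+R)$. Then $W(\nu_t,\nu_0)\le t\sqrt Q\le tR<\delta$. So (1) gives
$$F(\nu_1)\ge F(\nu_0)-1/t=F(\nu_0)-1-R/\delta.$$
Proposition 2 now applies to $f=\tau F$, and (8) is (2).

**Step 3: general $\lambda$.** We have
$$m_2(\nu_t)=(1-t)m_2(\nu_0)+tm_2(\nu_1)-t(1-t)Q.$$
Hence $F_0=F-\frac\lambda2m_2$ satisfies (1) with $\lambda=0$. It is lower semicontinuous because $m_2$ is $W$-continuous.

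Write $\hat\mu=\operatorname{law}(X/\alpha)$ for $X\sim\mu$. This dilation divides all distances by $\alpha$, so $\hat B=\{\hat\mu:\mu\in B\}$ is weakly convex. By (6), $(X,Y)$ is optimal if and only if $(X/\alpha,Y)$ is. Thus $F_0$ is convex along generalized geodesics with bases in $\hat B$. Again by (6),
$$\tau\Phi_\tau(\mu,\nu)=\alpha\Big[\frac\tau\alpha F_0(\nu)+\frac12W^2(\hat\mu,\nu)\Big]+\frac12\Big(1-\frac1\alpha\Big)m_2(\mu).$$
Let $J$ and $G$ be the resolvent and gap of Proposition 2 for $f=\frac\tau\alpha F_0$, which is covered by Step 2. Then $J_\tau\mu=J\hat\mu$ and $\tau G_\tau(\mu,\nu)=\alpha G(\hat\mu,\nu)$. Applying (8) to $\hat\mu,\hat\mu'$ and multiplying by $\alpha$ gives (2). ∎

## 4. Proof of Theorem B

By Proposition 2, applied to $\tau f$, it suffices to show that (4) implies admissibility.

Let $\gamma:[0,1]\to\mathcal M$ be a geodesic from $x$ to $z$. Put $w_0=1-t$, $w_1=t$, and
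$$\ell=d(x,z),\qquad \ell_i=d(x,y_i),\qquad p_i=\partial_\gamma c(y_i),\qquad q_i=\ell_i^2+2p_i+\ell^2.$$
Since $\partial_\gamma c(z)=-\ell^2$, condition (4) gives $\sum w_ip_i\le-\ell^2$. Equivalently,
$$\ell^2\le\sum w_i\ell_i^2-\sum w_iq_i.$$
It remains to show that $\sum w_iq_i\ge t(1-t)q$ in both cases.

**Case (i).** By (3), $d^2(\gamma_s,y_i)\le\ell_i^2+2p_is+\ell^2s^2$. At $s=1$ this says $q_i\ge d^2(z,y_i)$. Therefore
$$\sum w_iq_i\ge t(1-t)\big(d(z,y_0)+d(z,y_1)\big)^2\ge t(1-t)\,d^2(y_0,y_1).$$

**Case (ii).** Put $a=\sum w_ia_i$. Apply (4) to the two halves of $(x_s)$. The right derivative of $c(x_s,z)$ at $0$ is then at least $a$, and the left derivative is at most $a$. By semiconcavity, both equal $a$.

Fix $\varepsilon\in(0,1)$. The function $k(s)=d^2(x_s,\gamma_\varepsilon)-s^2$ is concave. Applying (3) along $\gamma$ gives
$$k(s)\ge\varepsilon\big(d^2(x_s,z)-s^2\big)-\varepsilon(1-\varepsilon)\ell^2,$$
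and both sides equal $\varepsilon^2\ell^2$ at $s=0$. By Lemma 1, $k'(0)=2\varepsilon a$. Concavity now gives
$$d^2(x_s,\gamma_\varepsilon)\le s^2+2\varepsilon as+\varepsilon^2\ell^2.$$

Fix $\sigma\in\mathbb R$ and take $s=\sigma\varepsilon$ with $\varepsilon$ small. Then $d(x_{\sigma\varepsilon},\gamma_\varepsilon)\le\varepsilon m$, where $m\ge0$ and $m^2=\sigma^2+2a\sigma+\ell^2$. By the triangle inequality,
$$c(\gamma_\varepsilon,y_i)\ge c(x_{\sigma\varepsilon},y_i)-(\ell_i+O(\varepsilon))\,\varepsilon m.$$
Subtract $c(x,y_i)$, divide by $\varepsilon$, and let $\varepsilon\downarrow0$. This yields
$$p_i\ge\sigma a_i-\ell_im\ge\sigma a_i-\tfrac12(\ell_i^2+m^2),$$
that is, $q_i\ge2\sigma(a_i-a)-\sigma^2$. Choosing $\sigma=a_i-a$ for each $i$, we conclude that
$$\sum w_iq_i\ge\sum w_i(a_i-a)^2=t(1-t)(a_1-a_0)^2.\qquad∎$$

## 5. Proof of Theorem C

On the unit sphere use longitude $x$ and latitude $y$, so that the metric is $\cos^2y\,dx^2+dy^2$. Let $\mathcal M$ be the closed cap of radius $D/2$ about $(0,0)$, with $D$ small. It is convex and has diameter $D$. All $O(\cdot)$ terms below have absolute constants. Set
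$$\phi=x+\tfrac12x^2+\tfrac k2y^2,\qquad k=\tfrac25D.$$
The components of the Riemannian Hessian of $\phi$ are
$$H_{xx}=1-ky\sin y\cos y,\qquad H_{xy}=(1+x)\tan y,\qquad H_{yy}=k.$$
Hence, on $\mathcal M$,
$$\operatorname{Hess}\phi\ge k-O(D^2),\qquad|\nabla\phi|\le1+O(D).\tag{13}$$

**Condition (5) holds.** Let $w,v_0,v_1\in\mathcal M$ and $\delta=d(v_0,v_1)$. If $\delta=0$, take the constant curve. Otherwise let $(m_t)_{t\in[0,1]}$ be the geodesic from $v_0$ to $v_1$, and put $r_t=d(w,m_t)$. Let $p$ be the distance from $w$ to the great circle containing this geodesic, so that $p\le r_t$ for all $t$.

If $\beta_t$ is the angle between $\dot m_t$ and the direction to $w$, the law of sines gives $\sin r_t\sin\beta_t=\sin p$. The Hessian of $\frac12d^2(w,\cdot)$ has radial eigenvalue $1$ and tangential eigenvalue $r\cot r$. Therefore
$$\big(\tfrac12r_t^2\big)''=\delta^2\big[1-(1-r_t\cot r_t)\sin^2\beta_t\big]\ge\delta^2(1-\kappa p^2),$$
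where
$$\kappa=\sup_{0<r\le D}\frac{1-r\cot r}{\sin^2r}=\frac13+O(D^2).$$
If $r_t=0$, the second derivative equals $\delta^2$ and the bound still holds. Integrating, and then using $p\le r_t$, we get
$$\theta_t^2r_t^2\le(1-t)r_0^2+tr_1^2-t(1-t)\delta^2,\qquad\theta_t:=\sqrt{1-\kappa\delta^2t(1-t)}.$$

Define $\gamma_t=\exp_w(\theta_t\exp_w^{-1}m_t)$. This is a smooth curve in $\mathcal M$ from $v_0$ to $v_1$. Since $d(w,\gamma_t)=\theta_tr_t$, it satisfies the second line of (5). Moreover,
$$d(\gamma_t,m_t)=(1-\theta_t)r_t\le\big(\tfrac16+O(D^2)\big)D\,\delta^2t(1-t).$$
Together with (13), this gives
$$\phi(\gamma_t)\le(1-t)\phi(v_0)+t\phi(v_1)-t(1-t)\delta^2\Big(\frac D5-\frac D6-O(D^2)\Big).$$
For small $D$, the first line of (5) follows.

**The resolvent expands a distance.** Put $r=\frac9{10}D$ and $\tau=r/(1-r/2)$. Define
$$v_\eta=(-r/2,\eta),\qquad w_\eta=\exp_{v_\eta}\big(\tau\nabla\phi(v_\eta)\big).$$
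At $\eta=0$ we have $w_\eta=(r/2,0)$, so both points are interior to $\mathcal M$ for small $\eta$. The function $\tau\phi+\frac12d^2(w_\eta,\cdot)$ is strictly geodesically convex on $\mathcal M$, and $v_\eta$ is a critical point of it. Hence $J_\tau w_\eta=v_\eta$.

At $\eta=0$, the vector $\partial_\eta w_\eta$ is the value at time $1$ of a normal Jacobi field along the equator, traversed at speed $r$. Its initial value is $\partial_y$ and its initial derivative is $\tau k\,\partial_y$. So
$$|\partial_\eta w_\eta|=\cos r+\tau k\,\frac{\sin r}r=1-\frac{81}{200}D^2+\frac{72}{200}D^2+O(D^3).$$
For small $D$ this is less than $1=|\partial_\eta v_\eta|$. Thus $J_\tau$ is not $1$-Lipschitz. ∎

## 6. Consequences

Applying Theorem A to an indicator function gives the following.

**Corollary 3 (projections).** *Let $K\subset\mathcal P_2(\mathbb H)$ be nonempty and closed. Suppose that for every base in $\mathcal P_2(\mathbb H)$, any two points of $K$ are joined by a generalized geodesic in $K$. Then the metric projection onto $K$ is single-valued and $1$-Lipschitz.*

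The upper bound on the gap also gives a smoothing estimate that is valid in infinite dimensions.

**Corollary 4 (entropy–cost inequality).** *Let $\pi$ be a log-concave probability measure on $\mathbb H$, and let $F=\mathrm{KL}(\cdot\,|\,\pi)$ be the relative entropy. For $\mu,\mu'\in\overline{D(F)}$,*
$$W(J_\tau\mu,J_\tau\mu')\le W(\mu,\mu'),\qquad\mathrm{KL}(J_\tau\mu\,|\,J_\tau\mu')\le\frac{W^2(\mu,\mu')}{2\tau}.$$

*Proof.* $F$ is lower semicontinuous and convex along generalized geodesics [AGS, Theorem 9.4.11], so Theorem A applies. Put $\nu=J_\tau\mu$ and $\rho=J_\tau\mu'$, and consider the mixture $\rho_t=(1-t)\rho+t\nu$. Then
$$F(\rho_t)=(1-t)F(\rho)+tF(\nu)-(1-t)\mathrm{KL}(\rho|\rho_t)-t\,\mathrm{KL}(\nu|\rho_t).$$
Since $W^2(\mu',\cdot)$ is convex under mixtures,
$$0\le G_\tau(\mu',\rho_t)\le t\,G_\tau(\mu',\nu)-t\,\mathrm{KL}(\nu|\rho_t).$$
Divide by $t$ and let $t\downarrow0$. Lower semicontinuity of relative entropy gives $\mathrm{KL}(\nu|\rho)\le G_\tau(\mu',\nu)$. Now use (2). ∎

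The entropy resolvent can fail to be nonexpansive on a closed Ricci-flat manifold [HZ]. On the round sphere it is nonexpansive.

**Corollary 5 (the sphere).** *On $\mathcal P_2(\mathbb S^n)$, every resolvent of the entropy is $1$-Lipschitz. So is the projection onto the set of densities bounded by a given constant, when that set is nonempty.*

*Proof.* The space $\mathcal P_2(\mathbb S^n)$ is compact and geodesic, and it satisfies (3) [St, Proposition 2.10]. Both functionals are lower semicontinuous and bounded below. Let $B$ be the set of absolutely continuous measures, which is dense and weakly convex [CMS].

For $\mu,\nu_0,\nu_1\in B$, let $T_i=\exp(\nabla\varphi_i)$ be the optimal maps from $\mu$ to $\nu_i$, with $\varphi_i$ $c$-convex. Put $\varphi_t=(1-t)\varphi_0+t\varphi_1$, $T_t=\exp(\nabla\varphi_t)$ and $\nu_t=(T_t)_\#\mu$.

Sei [Se, Lemma 1 and Theorem 1] proves that $\varphi_t$ is $c$-convex, so $T_t$ is optimal. He also proves that the Jacobian determinants satisfy $j_t\ge j_0^{1-t}j_1^t$ almost everywhere. The Jacobian equation for optimal maps between densities [CMS, Theorem 4.2] reads $\mu=(\nu_i\circ T_i)\,j_i$, $\mu$-almost everywhere. Thus $j_t>0$ $\mu$-almost everywhere, and $\nu_t$ has a density by the area formula. The Jacobian equation for $T_t$ then gives
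$$\nu_t\circ T_t\le(\nu_0\circ T_0)^{1-t}(\nu_1\circ T_1)^t\qquad\mu\text{-a.e.}$$
This inequality preserves an upper bound on the density. Taking logarithms and integrating against $\mu$ gives the convexity inequality for the entropy.

It remains to check admissibility. Let $X\sim\mu$, $\xi_i=\nabla\varphi_i(X)$ and $Q=\mathbb E|\xi_1-\xi_0|^2$. Since $W^2(\mu,\nu_t)\le\mathbb E|(1-t)\xi_0+t\xi_1|^2$, inequality (7) holds with $q=Q$. Each map $\exp_x$ is $1$-Lipschitz, so $W^2(\nu_0,\nu_1)\le Q$.

A unit-speed geodesic through $\mu$ has the form $\mu_s=\operatorname{law}(\exp_X(sV))$ with $\mathbb E|V|^2=1$. Then $W^2(\mu_s,\nu_i)\le\mathbb E|sV-\xi_i|^2$, with equality at $s=0$. So $a_i=-\mathbb E\langle V,\xi_i\rangle$ and $(a_1-a_0)^2\le Q$. Proposition 2 applies. ∎

Finally we return to the scheme of [CG], whose constraint set is not geodesically convex. Let $S(\rho)=\int\rho\log\rho$ on $\mathbb R^n$, and let $\mathcal E$ be the set of densities with mean $0$ and $m_2=n$. For $\mu\in\mathcal E$, let $K_h\mu$ minimize $hS+\frac12W^2(\mu,\cdot)$ over $\mathcal E$.

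**Corollary 6 (the constrained step is a strict contraction).** *For $\mu,\mu'\in\mathcal E$ and $h>0$,*
$$W(K_h\mu,K_h\mu')\le\alpha^{-1}W(\mu,\mu'),\qquad\alpha=\tfrac h2+\sqrt{1+\tfrac{h^2}4}.$$

*Proof.* Let $C$ be the set of centered measures with $m_2\le n$. It is closed and is preserved by interpolation along any coupling. Put $\lambda=(\alpha-1)/h$, and let $F=S+\frac\lambda2m_2$ on $C$ and $F=\infty$ elsewhere. The entropy is convex along generalized geodesics [AGS, Proposition 9.3.9]. So Theorem A applies to $F$ with $\tau=h$ and the dense set $B=D(S)$.

Since $m_2$ is constant on $\mathcal E$, it suffices to show that $\rho=J_h\mu$ lies in $\mathcal E$ whenever $\mu\in\mathcal E$. The measure $\rho$ minimizes $hS+\frac\alpha2m_2-T(\mu,\cdot)$ over $C$.

Suppose $m_2(\rho)<n$. Let $Y\sim\rho$ and $X=\nabla u(Y)\sim\mu$, with $u$ convex. For small $t>0$, the laws of $(1+t)Y$ and $Y+tX$ belong to $C$. The first has entropy $S(\rho)-n\log(1+t)$. By McCann's change of variables formula [Mc], the second has entropy $S(\rho)-\mathbb E\log\det(I+tD^2u(Y))\le S(\rho)$.

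Using $T(\mu,\operatorname{law}Z)\ge\mathbb E\langle X,Z\rangle$ and letting $t\downarrow0$, minimality gives
$$\mathbb E\langle\alpha Y-X,Y\rangle\ge hn,\qquad\mathbb E\langle\alpha Y-X,X\rangle\ge0.$$
Multiply the first inequality by $\alpha$ and add the second. This yields $\alpha^2m_2(\rho)\ge(1+\alpha h)n=\alpha^2n$, a contradiction. ∎

The last argument is a quantitative form of the growth of the second moment under a JKO step, which was conjectured in [CG] and proved by Tudorascu [Tu].
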